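\documentclass[letterpaper, 11pt, reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb, enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{wide, labelindent=0pt, label=(\arabic*), topsep=4pt, itemsep=4pt}

\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbG}{\mathbb{G}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbR}{\mathbb{R}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcJ}{\mathcal{J}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\an}{\mathrm{an}}
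\newcommand{\red}{\mathrm{red}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\wt}{\widetilde}
\newcommand{\lr}{\longrightarrow}

\begin{document}

\title[Failure of the Poincar\'e lemma for currents]{Failure of the Poincar\'e lemma for currents on Berkovich spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $d''$-Poincar\'e lemma is false for the currents of Chambert-Loir--Ducros. Let $K$ be a complete, algebraically closed, nontrivially valued non-archimedean field whose residue field is not algebraic over a finite field. Then the lemma fails on an abelian surface with good reduction over $K$, and on every smooth $K$-analytic space of dimension at least three. The obstruction comes from indecomposable $K_1$-cycles on surfaces over the residue field. Over the remaining fields, such as $\mbC_p$, we prove that the lemma would imply a case of Parshin's conjecture.
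\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

On a complex manifold, the $\bar\partial$-Poincar\'e lemma holds both for smooth forms and for currents. This is why the two compute the same cohomology, and it underlies much of the analysis in Arakelov geometry. Chambert-Loir--Ducros \cite{CLD}, building on Lagerberg's superforms \cite{Lag}, have defined non-archimedean counterparts of both complexes. For a smooth Berkovich space $X$ that is purely of dimension $n$, there are sheaves $A^{p,q}$ of smooth real-valued forms with differentials $d'$ and $d''$. A current of bidegree $(p,q)$ is a continuous linear form on $A_c^{n-p,n-q}$, and currents form complexes of sheaves
\begin{equation}\label{eq:complex}
D^{p,0}\overset{d''}{\lr} D^{p,1}\overset{d''}{\lr}\cdots\overset{d''}{\lr} D^{p,n}\lr 0.
\end{equation}
P. Jell \cite{Jell_Poincare} proved that $A^{p,\bullet}$ is exact in positive degrees. We say that the \emph{Poincar\'e lemma for currents} holds at $x\in X$ in bidegree $(p,q)$, where $q\geq 1$, if the stalk of \eqref{eq:complex} at $x$ is exact at $D^{p,q}_x$.

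It is a basic question whether this second half of the classical picture carries over. To our knowledge, it has not been decided before. In this article, we answer it in the negative. The lemma fails on an abelian surface and, from dimension three onwards, even on the open polydisc. Our examples exist over every complete, algebraically closed and nontrivially valued field $K$ whose residue field $k$ is not algebraic over a finite field. We do not decide the question for $k=\overline{\mbF}_p$. There, we show that a positive answer would imply the vanishing of a higher Chow group with rational coefficients for every smooth projective surface over $k$.

The mechanism is as follows. Let $\eta$ be a point of an analytic surface whose residue field is the function field of a smooth projective surface $Y/k$. Near $\eta$, every skeleton is a cone over a finite graph. Some of its rays reduce to curves $C\subset Y$, and the sectors adjacent to such a ray reduce to points $P$ of the normalization of $C$. We attach a real number $a(C,P)$ to every such pair and integrate forms along the rays with these multiplicities. The weights of the skeleton turn out to be iterated tame symbols. It follows that the resulting current is closed whenever $a$ annihilates the tame symbols of $K_2(k(Y))$. We then show that it is not exact near $\eta$ if $a$ pairs nontrivially with a $K_1$-cycle on $Y$.

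There are several earlier results in this direction. Poincar\'e duality for smooth forms was proved by Jell--Shaw--Smacka \cite{JSS} for tropical manifolds and by Jell--Wanner \cite{JW} for Mumford curves. Jell \cite{Jell_Hodge} showed that it can fail for other curves, because of the Jacobians of their residue curves. A failure of duality need not involve the positive degrees of \eqref{eq:complex}, since it may also come from the kernel of the first map. Our examples can be seen as a two-dimensional and local relative of Jell's phenomenon. The use of Milnor $K$-theory to describe closed $(p,0)$-forms is due to Y. Liu \cite{Liu}, and it was developed further by Mikami \cite{Mikami} over trivially valued fields.

Our main tools are Ducros' skeletons \cite{Duc}, the weights on them defined by Chambert-Loir--Ducros \cite{CLD} and Gubler--Jell--Rabinoff \cite{GJR}, and the balancing condition for skeletons in the form given by Mihatsch \cite{Mih}. The $K_1$-cycle that we use is Collino's \cite{Collino}. Detecting such cycles by their boundary at a place of good reduction is a method of Mildenhall \cite{Mildenhall}, Flach \cite{Flach} and Spie\ss\ \cite{Spiess}.

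The precise statements are as follows.

\subsection{Residues}
Let $Y$ be a smooth projective surface over $k$. Its Gersten complex is
\begin{equation}\label{eq:gersten}
K_2(k(Y))\overset{\partial}{\lr}\bigoplus_{C\subset Y}k(C)^\times\overset{\dv}{\lr}\bigoplus_{P\in Y(k)}\mbZ,
\end{equation}
where $C$ runs through the integral curves on $Y$. We call the elements of $\ker(\dv)$ the \emph{$K_1$-cycles}. The middle cohomology of \eqref{eq:gersten} is $H^1(Y,\mcK_2)=\mathrm{CH}^2(Y,1)$. Its \emph{indecomposable part} is
$$I(Y):=\ker(\dv)\Big/\Big(\mathrm{Im}(\partial)+\bigoplus\nolimits_C k^\times\Big).$$
Examples with $I(Y)\otimes\mbQ\neq 0$ are well known from the works cited above. We include a proof that covers all fields of interest to us.

\begin{prop}[cf. Prop. \ref{prop:collino}]
If $k$ is not algebraic over a finite field, then there is a curve of genus two over $k$ whose Jacobian $Y$ satisfies $I(Y)\otimes\mbQ\neq0$.
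\end{prop}

\subsection{Currents}
Let $S$ be a smooth surface over $K$. Let $\eta\in S^\an$ be a point whose residue field $\wt{\mcH(\eta)}$ is the function field of a smooth projective surface $Y/k$. Our main construction realizes the dual of $I(Y)$ by germs of currents at $\eta$. It makes no assumption on $k$.

\begin{thm}[cf. Thm. \ref{thm:pairing}]\label{thm:intro_pairing}
There is an open neighborhood $X$ of $\eta$ such that every homomorphism $\lambda:I(Y)\to\mbR$ gives rise to a $d''$-closed current $T\in D^{0,1}(X)$ with the following property. For every $\xi\in I(Y)$ and every open neighborhood $U\subseteq X$ of $\eta$, there is a form $\omega\in A_c^{2,1}(U)$ with
$$d''\omega=0\quad\text{and}\quad T(\omega)=\lambda(\xi).$$
\end{thm}

If $\lambda\neq0$, then $T$ is not exact on any neighborhood of $\eta$. It is not even a weak limit of exact currents there.

\subsection{The Poincar\'e Lemma}
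Combining the two statements above with an embedding argument gives our main result.

\begin{thm}[cf. Thm. \ref{thm:main}]
Assume that $k$ is not algebraic over a finite field.
\begin{enumerate}
\item There is an abelian surface with good reduction over $K$ on which the Poincar\'e lemma for currents fails in bidegree $(0,1)$.
\item Let $Z$ be a smooth $K$-analytic space, purely of dimension $n\geq3$. Then the Poincar\'e lemma for currents fails in bidegree $(0,1)$ at a dense set of points of $Z$. If the value group of $K$ is countable, then the same holds in bidegree $(p,1)$ for all $0\leq p\leq n-2$.
\end{enumerate}
\end{thm}

The same argument says something about the excluded fields.

\begin{cor}[cf. Cor. \ref{cor:parshin}]
Assume that $k$ is algebraic over a finite field and that the Poincar\'e lemma for currents holds in bidegree $(0,1)$ on some nonempty smooth $K$-analytic space of pure dimension $n\geq3$. Then $\mathrm{CH}^2(Y,1)\otimes\mbQ=0$ for every smooth projective surface $Y/k$.
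\end{cor}

This vanishing is predicted by Parshin's conjecture and, as far as we know, open in general.

Two questions remain. One is whether conjectures on algebraic cycles over finite fields conversely imply the Poincar\'e lemma for currents over $\mbC_p$. The other is whether all cohomology sheaves of \eqref{eq:complex} can be expressed through higher Chow groups of residue varieties.

\section{Residues}

In this section, $k$ denotes an algebraically closed field. We write $K_n$ for the Milnor $K$-groups of a field.

\subsection{Flag Valuations}
Let $E/k$ be a finitely generated extension of transcendence degree $n$. By a \emph{flag valuation} of $E$, we mean a valuation $\nu$ that is trivial on $k$ and whose value group is $\mbZ^n$ with the lexicographic order. We identify equivalent valuations. A flag valuation is a composite of $n$ divisorial valuations. In particular, the coarsening $\nu_{\leq j}$ given by its first $j$ components has a finitely generated residue field of transcendence degree $n-j$. Composing tame symbols defines $\partial_\nu:K_n(E)\to\mbZ$. We normalize signs such that
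\begin{equation}\label{eq:det}
\partial_\nu\{h_1,\ldots,h_n\}=\det\big(\nu(h_1),\ldots,\nu(h_n)\big).
\end{equation}

Let $Y/k$ be a smooth projective surface. Consider pairs $(C,P)$ of an integral curve $C\subset Y$ and a closed point $P$ of its normalization $\wt C$. Each pair defines a flag valuation $\nu_{C,P}$ of $k(Y)$, whose symbol is $\partial_{C,P}=\ord_P\circ\,\partial_C$.

\begin{defn}
A \emph{cocycle} on $Y$ is a real-valued function $a$ on the set of all pairs $(C,P)$ such that
$$\sum_{(C,P)}a(C,P)\,\partial_{C,P}(s)=0\quad\text{for all }s\in K_2(k(Y)).$$
Its value on a $K_1$-cycle $\xi=(\xi_C)_C$ is $a(\xi):=\sum_{(C,P)}a(C,P)\ord_P(\xi_C)$.
\end{defn}

Both sums are finite. The function $a$ itself need not be bounded or finitely supported.

\begin{lem}\label{lem:extend}
Every homomorphism $\lambda:I(Y)\to\mbR$ has the form $\xi\mapsto a(\xi)$ for a cocycle $a$.
\end{lem}
\begin{proof}
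Let $G$ be the free abelian group on the pairs $(C,P)$. Taking divisors on normalizations defines a map $\bigoplus_C k(C)^\times\to G$ with kernel $\bigoplus_C k^\times$. Hence $I(Y)$ embeds into the quotient of $G$ by the image of $K_2(k(Y))$. Since $\mbR$ is divisible, $\lambda$ extends to this quotient.
\end{proof}

Let $F/k(Y)$ be a finite extension and $\nu$ a flag valuation of $F$. We put $a(\nu)=a(C,P)$ if $\nu$ restricts to $\nu_{C,P}$, and $a(\nu)=0$ if its restriction is not of this form. The first case occurs precisely when $\nu_{\leq1}$ is centered at the generic point of a curve $C\subset Y$. Then $P$ is the center on $\wt C$ of the second component of $\nu$.

\begin{lem}\label{lem:transfer}
Let $a$ be a cocycle and $s\in K_2(F)$. Then $\sum_\nu a(\nu)\partial_\nu(s)=0$, where the sum is over all flag valuations of $F$ and has finitely many nonzero terms.
\end{lem}
\begin{proof}
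Only valuations whose first component is a prime divisor on the normalization of $Y$ in $F$ can contribute, so the sum is finite. Tame symbols commute with norms \cite[\S7.4]{GS}. Applying this twice shows that the sum of $\partial_\nu(s)$ over all extensions $\nu$ of $\nu_{C,P}$ equals $\partial_{C,P}(N_{F/k(Y)}s)$. Now use the cocycle condition for $N_{F/k(Y)}s$.
\end{proof}

\subsection{An Indecomposable Cycle}

\begin{prop}\label{prop:collino}
Assume that $k$ is not algebraic over a finite field. There is a smooth projective curve of genus two over $k$ whose Jacobian $Y$ satisfies $I(Y)\otimes\mbQ\neq0$.
\end{prop}
\begin{proof}
\emph{Step 1: The curve.} By assumption, $k$ contains a global field $k_1$. Fix two finite places $w$ and $w'$ of $k_1$. In the following, we replace $k_1$ by finite extensions without further mention.

Over the residue field of $w$, choose two ordinary elliptic curves $E_1,E_2$ and glue them at their origins. Over the residue field of $w'$, choose a smooth curve of genus two with geometrically simple Jacobian. Such a curve exists: There is a geometrically simple abelian surface by \cite{HZ}. Over the algebraic closure, it is isogenous to a principally polarized one, which is then a Jacobian.

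The two stable curves lift to curves with smooth generic fiber over the completed local rings at $w$ and $w'$, cf. \cite[\S1]{DM}. These generic fibers have equations $y^2+h(x)y=g(x)$, and the stable reduction is a locally constant function of the coefficients. By weak approximation, there is a smooth curve $C/k_1$ with both of the prescribed reductions. Its Jacobian $J$ is geometrically simple because of the reduction at $w'$. Let $\mcC$ be its stable model over the valuation ring $R$ of $w$. The special fiber of $\mcC$ is $E_1\cup E_2$, and $J$ extends to an abelian scheme $\mcJ/R$ with special fiber $E_1\times E_2$.

\emph{Step 2: The cycle.} The hyperelliptic involution acts on $E_i$ as $-1$. Near a point of order two of $E_i$, its fixed scheme in $\mcC$ is cut out by one equation which does not vanish identically on $E_i$. So this scheme is flat over $R$ there. We obtain Weierstrass points $P_1,P_2\in C$ that specialize to smooth points of the special fiber, lying on $E_1$ resp. $E_2$. Pick $u\in k_1(C)^\times$ with $\dv(u)=2P_1-2P_2$. Let $\iota_j:C\to J$ be the embedding $x\mapsto[x-P_j]$. Since $[P_1-P_2]$ has order two,
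$$\xi:=(\iota_1(C),u)+(\iota_2(C),u)$$
is a $K_1$-cycle on $J$. This is the cycle from \cite{Collino}.

\emph{Step 3: Its boundary.} Put $Y=J_k$ and assume that $\xi$ is torsion in $I(Y)$. Then there is a relation
\begin{equation}\label{eq:relation}
N\xi=\partial s+\sum\nolimits_l(C_l,c_l),\qquad N\geq1,\ s\in K_2(k(Y)),\ c_l\in k^\times.
\end{equation}
It is defined over a finitely generated extension of $k_1$, and $w$ extends to a discrete valuation of that field. We replace $R$ by the corresponding valuation ring.

Given a $K_1$-cycle on the generic fiber of $\mcJ$, take the divisors of its functions on the closures of its curves. Their sum is a divisor $\delta$ on $E_1\times E_2$. For $\partial s$, this divisor is principal because the Gersten complex of $\mcJ$ is a complex. For $(C_l,c_l)$, it is $w(c_l)$ times the specialization of $C_l$. Thus \eqref{eq:relation} shows that $N\delta(\xi)$ is numerically equivalent to the specialization of a divisor $D$ on the generic fiber.

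Let $m_i$ be the order of $u$ along $E_i\subset\mcC$. Then $m_1\neq m_2$. Otherwise, the horizontal divisor $2P_1-2P_2$ would be principal on $\mcC$, but it has degree $2$ on $E_1$. The maps $\iota_j$ extend to the minimal regular model of $C$ by \cite[\S8.4, Cor. 6]{BLR}. They contract its rational components and map each $E_i$ isomorphically onto a translate of the factor $E_i$. Therefore, up to numerical equivalence, $\delta(\xi)=2m_1E_1+2m_2E_2$ and $\iota_1(C)$ specializes to $E_1+E_2$. The divisor $M=D-2Nm_2\,\iota_1(C)$ then specializes to a nonzero multiple of $E_1$. So $M^2=0$ although $M$ is not numerically trivial. The homomorphism $J\to J^\vee$ defined by $M$ is hence neither zero nor an isogeny. This contradicts the simplicity of $J$.
\end{proof}

\section{Skeletons}

From now on, $K$ is a complete algebraically closed field with nontrivial additive valuation $v:K^\times\to\mbR$, valuation ring $K^\circ$, value group $\Gamma$ and residue field $k$. Analytic spaces are meant in the sense of Berkovich \cite{Ber}. In particular, smooth spaces have no boundary. We write $v(g)$ for the function $x\mapsto v_x(g)=-\log|g(x)|$.

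\subsection{Weights and Forms}\label{ss:weights}
Let $V$ be a smooth integral variety of dimension $n$ over $K$, and let $f=(f_1,\ldots,f_r)$ be a tuple in $K(V)^\times$. Denote by $V_f$ the open subvariety where all $f_i$ are regular and invertible, and put $t_f=(v(f_i))_i:V_f^\an\to\mbR^r$. The \emph{skeleton} $\Sigma_f\subseteq V_f^\an$ is the union, over all subtuples $h$ of length $n$, of the preimages under $h$ of the standard skeleton of $\mbG_m^{n,\an}$. It is closed in $V_f^\an$, and its points are valuations of $K(V)$. We use the following known facts. A convenient reference for all of them is \cite[\S3.1 and \S4]{Mih}, except where another one is given.

\begin{enumerate}
\item The skeleton is a piecewise linear space, purely of dimension $n$. For every $g\in K(V)^\times$, the function $v(g)$ is piecewise linear on $\Sigma_f$. These structures are defined by rational slopes and constants from $\Gamma$. The intersection of $\Sigma_f$ with a compact analytic domain of $V_f^\an$ is a piecewise linear subspace \cite[Thm. 5.1]{Duc}. If $h$ has length $n$, then finitely many functions $v(g)$ separate the points of $\Sigma_h$, cf. \cite[Thm. 1.2]{Duc}.

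All our computations take place in the interior of a compact polyhedral subset of $\Sigma_f$. By a \emph{decomposition}, we mean a finite complex of polytopes, called \emph{cells}, that covers such a subset and on whose members $t_f$ is affine and injective. We call it \emph{rational} if $t_f$ maps its vertices to $\Gamma^r$. We write $\sigma^\circ$ for the relative interior of a cell and $N_\sigma$ for its tangent space. For a subtuple $h$ of $f$, the skeleton $\Sigma_h$ is the union of the $n$-cells on which $t_h$ is injective.

\item Every $n$-cell $\sigma$ has a \emph{weight} $\mu_\sigma\in\bigwedge^nN_\sigma$, defined up to sign and unchanged when $f$ is enlarged \cite{GJR}. An orientation of $\sigma$ fixes the sign. For a subtuple $h$ of length $n$, put
$$m_h(\sigma):=\big\langle dv(h_1)\wedge\ldots\wedge dv(h_n),\,\mu_\sigma\big\rangle.$$
If $t_h$ is injective on $\sigma$, then $h:V_f^\an\to\mbG_m^{n,\an}$ is finite and flat near every point of $\sigma$, and $|m_h(\sigma)|$ is its local degree at the points of $\sigma^\circ$.

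\item The weights are \emph{balanced}, cf. \cite[\S3.1]{Mih} and \cite[Thm. 3.6.1]{CLD}. Let $\tau$ be an interior $(n-1)$-cell. Orient every $n$-cell $\sigma\supset\tau$ by a fixed basis of $N_\tau$, followed by a vector that points into $\sigma$. Then
\begin{equation}\label{eq:balanced}
\sum_{\sigma\supset\tau}m_h(\sigma)=0.
\end{equation}

\item Let $\alpha$ be a smooth $(n,q)$-form with compact support. By density of the rational functions, there is a tuple $f$ that \emph{presents} $\alpha$. This means that near each point of $\Supp\alpha$,
$$\alpha=\sum_{h,J}\varphi_{h,J}(t_f)\,d'v(h_1)\wedge\ldots\wedge d'v(h_n)\wedge d''v(f_J)$$
with smooth functions $\varphi_{h,J}$, where $h$ and $f_J$ are subtuples of $f$ of lengths $n$ and $q$. Then $\Supp\alpha\subseteq\Sigma_f$. On each oriented $n$-cell, contraction with the weight defines an ordinary $q$-form
\begin{equation}\label{eq:alpha_sigma}
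\alpha_\sigma=\sum_{h,J}\varphi_{h,J}(t_f)\,m_h(\sigma)\,dv(f_J).
\end{equation}
It does not depend on the presentation, and $(d''\alpha)_\sigma=(-1)^nd\alpha_\sigma$. The $n$-dimensional locus of a tropicalization is the image of the skeleton. Hence $\alpha=0$ if and only if all $\alpha_\sigma$ vanish.
\end{enumerate}

\subsection{Reduction along Cells}
A tuple $g=(g_0,\ldots,g_N)$ in $K(V)^\times$ defines a morphism $V_g\to\mbP^N_K$. Composing it with the reduction map of $\mbP^{N,\an}$ gives a map $\red_g:V_g^\an\to\mbP^N_k$ to the scheme $\mbP^N_k$. This map is defined on every skeleton. It is anticontinuous, meaning that preimages of closed subsets are open.

\begin{lem}\label{lem:constant}
Every rational decomposition has a rational subdivision such that $\red_g$ is constant on the relative interior of each cell.
\end{lem}
\begin{proof}
The preimage of a Zariski open subset is a closed piecewise linear subspace of $\Sigma_f$, defined with constants from $\Gamma$. So it suffices to show that $\red_g$ takes finitely many values on $\Sigma_h$, for every tuple $h$ of length $n$. After reordering and dividing, we may restrict attention to $g_0=1$ and to the points $x\in\Sigma_h$ with $v_x(g_j)\geq0$ for all $j$.

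If $\Sigma_h\neq\emptyset$, then $K(V)/K(h)$ is finite. So each $g_j$ satisfies a nontrivial equation
$$\sum_{u,l}q_{j,u,l}\,h^ug_j^l=0,\qquad q_{j,u,l}\in K,\ u\in\mbZ^n,\ l\geq0.$$
Put $c=t_h(x)$, and let $B_j$ be the set of all $(u,l)$ for which $v(q_{j,u,l})+\langle u,c\rangle$ is minimal. There are finitely many possibilities for the family $(B_j)_j$, and we fix one. Choose $(u_j,l_j)\in B_j$. Let $M\subseteq\mbZ^n$ be generated by all $u-u_j$ with $(u,l)\in B_j$ and $j\geq1$, and let $b_1,\ldots,b_e$ be a basis of $M$. The numbers $\langle b_i,c\rangle$ lie in $\Gamma$ and are determined by $(B_j)_j$. Fix $\gamma_i\in K$ with $v(\gamma_i)=-\langle b_i,c\rangle$. Since $x$ restricts to a monomial valuation of $K(h)$, the residues $z_i$ of $\gamma_ih^{b_i}$ at $x$ are algebraically independent over $k$.

Divide the $j$-th equation by $q_{j,u_j,l_j}h^{u_j}$ and reduce it at $x$. The terms outside of $B_j$ disappear. We find that the residue $\wt g_j$ is a root of a nonzero polynomial over $k(z_1,\ldots,z_e)$ which does not depend on $x$. This leaves finitely many possibilities for the ideal of relations of $\wt g_1,\ldots,\wt g_N$ over $k(z_1,\ldots,z_e)$, and hence over $k$. That ideal is $\red_g(x)$.
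\end{proof}

\subsection{Weights as Residues}
Fix a decomposition and a point $y$ in its interior whose value group is $\Gamma$. Let $E$ be the residue field of the valuation $y$. A statement is said to hold for \emph{small} $\varepsilon=(\varepsilon_1,\ldots,\varepsilon_n)\in\mbR_{>0}^n$ if it holds whenever $\varepsilon_1$ and all ratios $\varepsilon_{i+1}/\varepsilon_i$ are sufficiently small.

A \emph{flag} at $y$ in an $n$-cell $\sigma\ni y$ is a basis $e=(e_1,\ldots,e_n)$ of $N_\sigma$ that consists of rational vectors and satisfies
$$y_\varepsilon:=y+\varepsilon_1e_1+\ldots+\varepsilon_ne_n\in\sigma^\circ$$
for small $\varepsilon$. If $g\in K(V)$ has $v_y(g)=0$, then piecewise linearity gives
\begin{equation}\label{eq:flag_valuation}
v_{y_\varepsilon}(g)=\langle\varepsilon,\nu_e(\wt g)\rangle\qquad\text{for small }\varepsilon
\end{equation}
with a unique $\nu_e(\wt g)\in\mbQ^n$. This vector depends only on the residue $\wt g\in E^\times$, because functions with the same residue have the same valuation near $y$. In this way, we obtain a valuation $\nu_e$ of $E$ with values in the lexicographically ordered group $\mbQ^n$. It is trivial on $k$ and has rational rank $n$, since $t_f$ is injective on $\sigma$. So $E/k$ has transcendence degree $n$. It is finitely generated, being finite over the residue field of a Gauss valuation, and $\nu_e$ is a flag valuation.

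Let $h$ be a subtuple of $f$ of length $n$. After multiplying its entries by constants, which does not change $m_h$, we may assume that $t_h(y)=0$. We write $\{\wt h\}\in K_n(E)$ for the symbol of the residues. By \eqref{eq:det}, $\partial_{\nu_e}\{\wt h\}\neq0$ if and only if $t_h$ is injective on $\sigma$.

\begin{prop}\label{prop:flags}
\begin{enumerate}
\item Let $e$ and $e'$ be flags at $y$ in cells of $\Sigma_h$ such that $\nu_{e,\leq j}=\nu_{e',\leq j}$. Then $e$ and $e'$ have the same first $j$ steps: After a triangular change of $e'$ with positive diagonal, $y+\sum_{i\leq j}\varepsilon_ie_i$ and $y+\sum_{i\leq j}\varepsilon_ie_i'$ are the same point for small $\varepsilon$.
\item Every flag valuation $\nu$ of $E$ with $\partial_\nu\{\wt h\}\neq0$ comes from a flag at $y$.
\item If $e$ is a flag at $y$ in $\sigma$, and if $\sigma$ is oriented by $e$, then $m_h(\sigma)=\partial_{\nu_e}\{\wt h\}$.
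\end{enumerate}
\end{prop}
\begin{proof}
(1) The order preserving automorphisms of $\mbQ^j$ are triangular with positive diagonal. So we may arrange that the first $j$ components of $\nu_e$ and $\nu_{e'}$ agree as maps to $\mbQ^j$. Then every $v(g)$ takes the same value at the two points in question for small $\varepsilon$. Apply this to a finite family of functions that separates the points of $\Sigma_h$.

We prove (2) and (3) together. Both sides of (3) vanish if $t_h$ is not injective on $\sigma$. So let $\nu$ be a flag valuation with $\partial_\nu\{\wt h\}\neq0$. Then the $\wt h_i$ are algebraically independent, $z=h(y)$ is the Gauss point, and $\nu$ restricts to a monomial valuation $\nu_0$ of $k(\wt h)$. By \eqref{eq:det}, the ramification index of $\nu$ over $\nu_0$ is $b:=|\partial_\nu\{\wt h\}|$. The valuation $\nu_0$ comes from a flag at $z$ in the standard skeleton, and we write $z_\varepsilon$ for the points of that flag.

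Choose neighborhoods of $y$ and $z$ between which $h$ is finite and flat, with $y$ as the only preimage of $z$. For small $\varepsilon$, the preimages of $z_\varepsilon$ are the points $y_\varepsilon$ of the finitely many flags $e$ at $y$ that lift the given flag at $z$. The local degree at $y_\varepsilon\in\sigma^\circ$ is $|m_h(\sigma)|$. Every $\nu_e$ extends $\nu_0$, and distinct lifts give distinct extensions by (1).

\emph{Claim: The sum of the local degrees over all lifts $e$ with $\nu_e=\nu$ equals $b$.}

We use the generalized stability theorem \cite{Kuhlmann}, by which both $K(h)$ with the Gauss valuation and $k(\wt h)$ with $\nu_0$ are defectless. It implies that the degree of $h$ at $y$ is $[\mcH(y):\mcH(z)]=[E:k(\wt h)]$, and that the local degree of $\nu$ over $\nu_0$ is $b$. The extensions of $\nu_0$ to $E$ are pairwise incomparable. So there is $g\in K(V)$ with $v_y(g)=0$ such that $\wt g$ has positive value for $\nu$ and value zero for all other extensions. Let $\sum_jc_jt^j$ be the characteristic polynomial of $g$ for the finite flat map $h$. The $c_j$ are analytic near $z$, and $\sum_j\wt c_jt^j$ is the characteristic polynomial of $\wt g$ over $k(\wt h)$. With respect to an extension of $\nu_0$ to an algebraic closure, exactly $b$ roots of the latter have positive value and the others have value zero. Hence all $\wt c_j$ are integral for $\nu_0$, and $b$ is the least index for which $\wt c_j$ is a unit.

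By \eqref{eq:flag_valuation}, applied to rational approximations of the $c_j$, it follows for small $\varepsilon$ that $v_{z_\varepsilon}(c_j)\geq0$ for all $j$, and that $b$ is the least index for which equality holds. So there are exactly $b$ preimages of $z_\varepsilon$, counted with local degrees, at which $v(g)>0$. By the choice of $g$, these are the $y_\varepsilon$ with $\nu_e=\nu$. This proves the claim.

Since $b>0$, there is a lift $e$ with $\nu_e=\nu$, which is (2). It is unique, so $|m_h(\sigma)|=b$. Both sides of (3) have the sign of $\det(dv(h_j)(e_i))_{i,j}$, and the proof is complete.
\end{proof}

\section{Currents}

\subsection{The Current of a Cocycle}\label{ss:construction}
Let $S$ be a smooth integral surface over $K$. Let $\eta\in S^\an$ be a point whose residue field is $k(Y)$, for a smooth projective surface $Y/k$. Then $\eta$ is a valuation of $K(S)$ with value group $\Gamma$. Choose a closed immersion $Y\subseteq\mbP^N_k$ that is given by nonzero rational functions, lift these to a tuple $g$ in $K(S)$, and replace $S$ by $S_g$. The set $\red_g^{-1}(Y)$ is an open neighborhood of $\eta$. Only finitely many of its points reduce to the generic point of $Y$, since they all extend the Gauss valuation on a fixed purely transcendental subfield of finite index. Removing those that differ from $\eta$ leaves an open neighborhood $X$ of $\eta$.

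In order to treat higher dimensions, we also fix $d\geq0$ and put
$$n=d+2,\qquad V=S\times\mbA^d,\qquad\Omega=X\times\mbA^{d,\an}.$$
Let $\pi:\Omega\to X$ be the projection and $r=\red_g\circ\pi:\Omega\to Y$. All decompositions are understood to lie in $\Omega$.

Let $C\subset Y$ be an integral curve with generic point $\eta_C$. Choose a projective embedding $\wt C\subseteq\mbP^M_k$ that is generically given by homogeneous polynomials on $\mbP^N_k$, none of which vanishes identically on $C$. Lift these polynomials to $K^\circ$ and substitute $g$. Together with $g$, the resulting tuple defines a reduction map $r_C$ from skeletons to $\mbP^N_k\times\mbP^M_k$ whose first component is $r$. We view $\wt C$ as a closed subscheme of this product. If $r(x)=\eta_C$, then $r_C(x)$ is the generic point of $\wt C$, and $r_C$ maps a neighborhood of $x$ to $\wt C$. On a small enough neighborhood, this map to $\wt C$ is independent of all choices. Indeed, for two choices, the joint reduction of $x$ lies on the diagonal of $\wt C\times\wt C$, and so do the reductions of nearby points.

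A decomposition is called \emph{admissible} if $r$ is constant on the relative interior of every cell, and if the same holds for $r_C$ whenever $\eta_C$ is one of the values of $r$. Rational admissible decompositions exist by Lem. \ref{lem:constant}. We write $r(\sigma)$ and $r_C(\sigma)$ for the values on $\sigma^\circ$. If $\tau$ is a face of $\sigma$, then $r(\sigma)$ is a specialization of $r(\tau)$, and similarly for $r_C$.

Fix a cocycle $a$ on $Y$. For a facet $\tau$ of an $n$-cell $\sigma$, we set
$$a(\tau,\sigma):=\begin{cases}a(C,P)&\text{if $r(\tau)=\eta_C$ and $r_C(\sigma)=P$ is a closed point of $\wt C$,}\\0&\text{otherwise.}\end{cases}$$

\begin{defn}
Given $\alpha\in A_c^{n,n-1}(\Omega)$, choose a tuple $f$ that presents $\alpha$ and an admissible decomposition of a neighborhood of $\Supp\alpha$ in $\Sigma_f$. Define
\begin{equation}\label{eq:def_T}
T_a(\alpha):=\sum_{\tau\subset\sigma}a(\tau,\sigma)\int_\tau\alpha_\sigma.
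\end{equation}
Here $\sigma$ runs through the $n$-cells, each with any orientation, and $\tau$ runs through the facets of $\sigma$ with the boundary orientation.
\end{defn}

\begin{lem}
The number $T_a(\alpha)$ is well defined, and $T_a$ is a current of bidegree $(0,1)$ on $\Omega$.
\end{lem}
\begin{proof}
Reversing the orientation of $\sigma$ changes both $\alpha_\sigma$ and the orientation of $\tau$ by a sign. Next consider a subdivision, not necessarily rational. If a new facet $\tau'\subset\sigma'$ meets the interior of an old $n$-cell, then $r$ and the $r_C$ take the same values on $\tau'$ and $\sigma'$. So $a(\tau',\sigma')=0$. All other new pairs inherit their coefficient from an old pair, and the sum is unchanged. If $f$ is enlarged, then $\alpha_\sigma=0$ on all additional cells by \eqref{eq:alpha_sigma}. Thus $T_a$ is a well defined linear form.

Let $\alpha_i\to0$ be a convergent net in the sense of \cite[\S4.1]{CLD}. This means that finitely many affinoid domains $W_j$ cover all supports, that all $\alpha_i\vert_{W_j}$ are presented by one tuple $f^{(j)}$ of units on $W_j$, and that the coefficients converge uniformly with their derivatives on the polytopes of $t_{f^{(j)}}(W_j)$. After refining the covering, we may replace $f^{(j)}$ by rational functions with the same valuations. Let $f$ be the union of these tuples. Fix an admissible decomposition of a neighborhood of $\bigcup_j(\Sigma_{f^{(j)}}\cap W_j)$ in $\Sigma_f$ that has the members of this union as subcomplexes. By \eqref{eq:alpha_sigma}, only their cells contribute to $T_a(\alpha_i)$. So $T_a(\alpha_i)$ is a fixed finite linear combination of integrals of the coefficients over compact polytopes, and it tends to zero.
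\end{proof}

\subsection{Closedness}
Let $\rho$ be an interior $(n-2)$-cell of a rational admissible decomposition, and let $e_1,\ldots,e_{n-2}$ be a rational basis of $N_\rho$. Consider a chain $\rho\subset\tau\subset\sigma$ of cells of dimensions $n-2$, $n-1$ and $n$. We complete the basis by a rational vector $e_{n-1}$ that points from $\rho$ into $\tau$ and a rational vector $e_n$ that points from $\tau$ into $\sigma$. We write $m_h(\tau,\sigma)$ for $m_h(\sigma)$ with respect to the resulting orientation.

\begin{prop}\label{prop:key}
For every subtuple $h$ of $f$ of length $n$,
\begin{equation}\label{eq:key}
\sum_{\rho\subset\tau\subset\sigma}a(\tau,\sigma)\,m_h(\tau,\sigma)=0.
\end{equation}
\end{prop}
\begin{proof}
\emph{Case 1: $r(\rho)$ is a closed point.} Then so is every $r(\tau)$, and all coefficients vanish.

\emph{Case 2: $r(\rho)=\eta_C$ for a curve $C$.} Then $r_C(\kappa)\in\wt C$ for every cell $\kappa\supseteq\rho$. Put $b(\kappa)=a(C,P)$ if $r_C(\kappa)=P$ is a closed point, and $b(\kappa)=0$ if it is the generic point. We claim that
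$$a(\tau,\sigma)=b(\sigma)-b(\tau).$$
If $r_C(\tau)$ is generic, this is the definition. If it is closed, then $r(\tau)$ is closed and $r_C(\sigma)=r_C(\tau)$, so both sides vanish. Now every $\sigma$ has exactly two facets that contain $\rho$, and they define opposite orientations. Hence the terms $b(\sigma)m_h(\tau,\sigma)$ cancel in pairs. For fixed $\tau$, the terms $b(\tau)m_h(\tau,\sigma)$ sum to zero by the balancing condition \eqref{eq:balanced}.

\emph{Case 3: $r(\rho)$ is the generic point of $Y$.} Then $\pi(\rho^\circ)=\{\eta\}$. We may assume that $t_h$ is injective on some $\sigma\supset\rho$, since otherwise all terms vanish. Let $y$ be the average of the vertices of $\rho$. Then $y\in\Sigma_h$ and $t_h(y)\in\Gamma^n$, so $y$ has value group $\Gamma$. Rescale $h$ such that $t_h(y)=0$, and let $E$ be the residue field of $y$.

Every chain $\rho\subset\tau\subset\sigma$ defines a flag $e$ at $y$. The coarsening $\mu=\nu_{e,\leq n-2}$ is the same for all chains. Let $F$ be its residue field, and let $\nu_{\tau,\sigma}$ be the flag valuation of $F$ that is induced by $\nu_e$. Because $\pi$ is constant on $\rho^\circ$, the valuation $\mu$ is trivial on $k(Y)\subseteq E$. So $F$ is an extension of $k(Y)$. It is finite because $F/k$ is finitely generated of transcendence degree two. Let $s\in K_2(F)$ be the image of $\{\wt h\}$ under the iterated tame symbol of $\mu$. Prop. \ref{prop:flags} (3) states that
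$$m_h(\tau,\sigma)=\partial_{\nu_{\tau,\sigma}}(s).$$
By \eqref{eq:flag_valuation} and admissibility, the first component of $\nu_{\tau,\sigma}$ has center $r(\tau)$ on $Y$. If this center is $\eta_C$, then the second component has center $r_C(\sigma)$ on $\wt C$ for the same reason. Thus $a(\tau,\sigma)=a(\nu_{\tau,\sigma})$.

Conversely, let $\nu$ be a flag valuation of $F$ with $a(\nu)\partial_\nu(s)\neq0$. By Prop. \ref{prop:flags} (2), the composite of $\mu$ and $\nu$ comes from a flag $e$ at $y$ in some cell $\sigma$. By Prop. \ref{prop:flags} (1), we may take its first $n-2$ vectors to be the given basis of $N_\rho$. If $e_{n-1}$ pointed into the interior of $\sigma$, then the first component of $\nu$ would have center $r(\sigma)$, so that $r(\sigma)=\eta_C$ for a curve $C$. Its second component would then be centered at the generic point $r_C(\sigma)$ of $\wt C$, although this center is a closed point. So $e_{n-1}$ points along a facet $\tau$, and $\nu=\nu_{\tau,\sigma}$. The chain is unique by Prop. \ref{prop:flags} (1).

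We have shown that the sum in \eqref{eq:key} equals $\sum_\nu a(\nu)\partial_\nu(s)$. It vanishes by Lem. \ref{lem:transfer}.
\end{proof}

\begin{cor}\label{cor:closed}
The current $T_a$ is $d''$-closed.
\end{cor}
\begin{proof}
We need to see that $T_a(d''\gamma)=0$ for all $\gamma\in A_c^{n,n-2}(\Omega)$. Using a smooth partition of unity \cite[Prop. 3.3.6]{CLD}, we may assume that $\gamma$ has a single presentation, with coefficients $\varphi_{h,J}$, on a neighborhood of its support. Apply Stokes' Theorem to each $\tau$ in \eqref{eq:def_T} and substitute \eqref{eq:alpha_sigma}. Up to a sign that depends only on $n$, the result is
$$\sum_\rho\sum_{h,J}\Big(\sum_{\rho\subset\tau\subset\sigma}a(\tau,\sigma)\,m_h(\tau,\sigma)\Big)\int_\rho\varphi_{h,J}(t_f)\,dv(f_J).$$
Only interior cells $\rho$ contribute, and the inner sums vanish by Prop. \ref{prop:key}.
\end{proof}

\subsection{Test Forms}
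We now take $d=0$, so that $\Omega=X$.

\begin{thm}\label{thm:pairing}
Let $a$ be a cocycle on $Y$, let $\xi$ be a $K_1$-cycle on $Y$, and let $U\subseteq X$ be an open neighborhood of $\eta$. There is a form $\omega\in A_c^{2,1}(U)$ such that $d''\omega=0$ and $T_a(\omega)=a(\xi)$.
\end{thm}

Together with Lem. \ref{lem:extend} and Cor. \ref{cor:closed}, this proves Thm. \ref{thm:intro_pairing}.

\begin{proof}
\emph{Step 1: Local symbols.} The Gersten complex is a resolution of $K_2$ for every local ring of $Y$, cf. \cite[\S7, Thm. 5.11]{Quillen}. Hence there are a finite open covering $Y=\bigcup_iY_i$ and elements $s_i\in K_2(k(Y))$ such that $\partial_C(s_i)=\xi_C$ for all curves $C$ that meet $Y_i$. Write $s_i=\sum_l\{\wt u_{il},\wt w_{il}\}$ with $u_{il},w_{il}\in K(S)$ of valuation zero at $\eta$, and put
$$\theta_i=\sum_l d'v(u_{il})\wedge d'v(w_{il}).$$
Let $f$ consist of all $u_{il}$ and $w_{il}$, together with two functions whose residues at $\eta$ are algebraically independent. Then $\eta\in\Sigma_f$. Shrinking $U$, we may assume that $U\subseteq S_f^\an$, so that the $\theta_i$ are smooth forms on $U$.

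Choose a compact neighborhood $L$ of $\eta$ in $\Sigma_f\cap U$ that is a cone with apex $\eta$, together with an admissible decomposition into triangles with vertex $\eta$. We call these triangles the \emph{sectors}, and the edges through $\eta$ the \emph{rays}. Let $\ell:L\to[0,1]$ be the radial coordinate. We take $L$ so small that $\{\ell<1\}$ is open in $\Sigma_f$. A ray $\tau$ of a sector $\sigma$ defines an orientation of $\sigma$ and a flag valuation $\nu_{\tau,\sigma}$ of $k(Y)$. For this orientation, Prop. \ref{prop:flags} (3) shows that $(\theta_i)_\sigma$ is the constant
\begin{equation}\label{eq:theta}
(\theta_i)_\sigma=\partial_{\nu_{\tau,\sigma}}(s_i).
\end{equation}

\emph{Claim: If $r(\tau)\in Y_i\cap Y_j$, then $(\theta_i)_\sigma=(\theta_j)_\sigma$ for every sector $\sigma\supset\tau$.}

The element $s_i-s_j$ has trivial tame symbol along every curve through $r(\tau)$. By the Gersten resolution, it comes from $K_2(\mcO_{Y,r(\tau)})$. This group is generated by symbols of units \cite[Ch. III, \S5]{Weibel}. The first component of $\nu_{\tau,\sigma}$ is centered at $r(\tau)$, so it vanishes on these units. The claim now follows from \eqref{eq:det} and \eqref{eq:theta}.

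For each ray $\tau$, pick $i(\tau)$ with $r(\tau)\in Y_{i(\tau)}$. Let $\tau$ and $\tau'$ be the two rays of a sector $\sigma$, and pick $j$ with $r(\sigma)\in Y_j$. The open set $Y_j$ contains the generizations $r(\tau)$ and $r(\tau')$ of $r(\sigma)$. So for either orientation of $\sigma$, the claim gives
\begin{equation}\label{eq:c_sigma}
c_\sigma:=(\theta_{i(\tau)})_\sigma=(\theta_j)_\sigma=(\theta_{i(\tau')})_\sigma.
\end{equation}

\emph{Step 2: Gluing.} Let $O_\tau$ be the set of points with $0<\ell<1$ that lie on $\tau$ or in the interior of a sector adjacent to $\tau$. These sets are open in $\Sigma_f$ and cover $\{0<\ell<1\}$. By \cite[Prop. 3.3.6]{CLD}, there are smooth functions $\psi_\tau$ and $\chi$ with compact support in $U$ that have the following properties.
\begin{enumerate}
\item We have $\Supp(\psi_\tau)\cap\Sigma_f\subseteq O_\tau$, and $\sum_\tau\psi_\tau=1$ on $\{1/4\leq\ell\leq3/4\}$.
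\item We have $\chi=1$ on $\{\ell\leq1/3\}$, and $\chi=0$ on $\Sigma_f\setminus\{\ell<2/3\}$.
\end{enumerate}
Define
$$\omega:=-\sum_\tau\psi_\tau\,\theta_{i(\tau)}\wedge d''\chi\ \in A_c^{2,1}(U).$$
A tuple that presents $\omega$ may be larger than $f$. However, the $d'$-part of $\omega$ only involves $f$, so $\omega_\sigma=0$ for all cells outside of $\Sigma_f$. The same holds outside of $L$. On a sector $\sigma$, the functions $\psi_\tau$ and $\chi$ are piecewise smooth, and \eqref{eq:c_sigma} gives
$$\omega_\sigma=-c_\sigma\Big(\sum_\tau\psi_\tau\Big)d\chi=-c_\sigma\,d\chi$$
on every piece. These forms are closed, so $d''\omega=0$ by \S\ref{ss:weights} (4).

\emph{Step 3: Evaluation.} Only the rays contribute to \eqref{eq:def_T}. If $\sigma$ is oriented by its ray $\tau$, then the boundary orientation of $\tau$ points away from $\eta$ and $\int_\tau d\chi=-1$. Using \eqref{eq:theta}, we obtain
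$$T_a(\omega)=\sum_{\tau\subset\sigma}a(\tau,\sigma)\,\partial_{\nu_{\tau,\sigma}}(s_{i(\tau)}).$$
We compare this with $a(\xi)$ as in Case 3 of the proof of Prop. \ref{prop:key}, with $\rho=\{\eta\}$. If $a(\tau,\sigma)\neq0$, then $\nu_{\tau,\sigma}=\nu_{C,P}$ for a curve $C$ that meets $Y_{i(\tau)}$, and the summand is $a(C,P)\ord_P(\xi_C)$. Conversely, assume $a(C,P)\ord_P(\xi_C)\neq0$. Then $\partial_{C,P}\{\wt u_{il},\wt w_{il}\}\neq0$ for some $i$ and $l$. So by Prop. \ref{prop:flags}, $\nu_{C,P}$ comes from a unique flag at $\eta$, and this flag starts along a ray by admissibility. Hence every nonzero term of $a(\xi)$ occurs exactly once, and $T_a(\omega)=a(\xi)$.
\end{proof}

\section{The Poincar\'e Lemma}

\subsection{Products with Affine Space}
We keep the notation of \S\ref{ss:construction} and allow any $d\geq0$ again. Let $t_1,\ldots,t_d$ be the coordinates of $\mbA^d$. Let $0\leq p\leq d$, and let $c_1,\ldots,c_p\in\mbR$ be linearly independent in the $\mbQ$-vector space $\mbR/\Gamma$. Since $\eta$ has value group $\Gamma$, there is a unique point $x_c\in\Omega$ with
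\begin{equation}\label{eq:point}
\pi(x_c)=\eta,\qquad v_{x_c}(t_i)=c_i\ \ (i\leq p),\qquad t_i(x_c)=0\ \ (i>p).
\end{equation}
For $p=0$, this is the point $(\eta,0)$.

\begin{prop}\label{prop:product}
If $I(Y)\otimes\mbQ\neq0$, then the Poincar\'e lemma for currents fails at $x_c$ in bidegree $(p,1)$.
\end{prop}
\begin{proof}
By Lem. \ref{lem:extend}, there are a cocycle $a$ and a $K_1$-cycle $\xi$ with $a(\xi)\neq0$. On the open subset of $\Omega$ where $t_1\cdots t_p\neq0$, consider the $(p,1)$-current
$$T=d'v(t_1)\wedge\ldots\wedge d'v(t_p)\wedge T_a.$$
It is $d''$-closed by Cor. \ref{cor:closed}.

The map $(\pi,v(t)):\Omega\to X\times(-\infty,\infty]^d$ is proper, and $x_c$ is the only point in its fiber. So every neighborhood $W$ of $x_c$ contains the preimage of a product $U\times B$, where $U$ is an open neighborhood of $\eta$ and $B$ one of $(c_1,\ldots,c_p,\infty,\ldots,\infty)$. Choose $\omega\in A_c^{2,1}(U)$ as in Thm. \ref{thm:pairing}. Also choose a smooth function $\varphi$ of integral $1$ with compact support in $B\cap\mbR^d$. The form
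$$\alpha=\pi^*\omega\wedge\varphi(v(t))\bigwedge_{i>p}d'v(t_i)\wedge\bigwedge_{i=1}^dd''v(t_i)$$
is $d''$-closed, of bidegree $(n-p,n-1)$, and has compact support in $W$.

Let $f$ present $\omega$. The only cells of $\Sigma_{(f,t)}$ that contribute to $T(\alpha)$ lie in $\Sigma_{(h,t)}$ for a pair $h$ from $f$. This skeleton consists of the Gauss extensions of the points of $\Sigma_h$, so it equals $\Sigma_h\times\mbR^d$. Its weights are the product weights because $(h,t)$ has the same local degrees as $h$. Moreover, $r$ and the $r_C$ factor through $\pi$. So we may evaluate \eqref{eq:def_T} on a product decomposition, and Fubini's Theorem gives $T(\alpha)=\pm a(\xi)\neq0$.

If we had $T\vert_W=d''R$ for a current $R$, then $T(\alpha)=\pm R(d''\alpha)=0$. Hence $T$ is not exact on any neighborhood of $x_c$.
\end{proof}

\subsection{Smooth Spaces}

\begin{prop}\label{prop:smooth}
Assume that there is a smooth projective surface $Y/k$ with $I(Y)\otimes\mbQ\neq0$. Let $Z$ be a smooth $K$-analytic space, purely of dimension $n\geq3$. Let $0\leq p\leq n-2$ be such that $p\leq\dim_\mbQ\mbR/\Gamma$. Then the Poincar\'e lemma for currents fails in bidegree $(p,1)$ at a dense set of points of $Z$.
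\end{prop}
\begin{proof}
Since $k$ is perfect, we may write $k(Y)=k(x_1,x_2)[x_3]/(\wt G)$ with a polynomial $\wt G\in k[x_1,x_2,x_3]$ that is monic and separable in $x_3$. Lift it to $G\in K^\circ[x_1,x_2,x_3]$, monic of the same degree in $x_3$. Then $G$ is irreducible. Let $S$ be the open subset of $V(G)\subset\mbA^3_K$ where $\partial G/\partial x_3\neq0$. The Gauss valuation of $K(x_1,x_2)$ has a unique extension $\eta$ to $K(S)$, and its residue field is $k(Y)$. So Prop. \ref{prop:product} applies to $(S,\eta)$, with $d=n-2$.

Consider the morphism
$$\Phi:S\times\mbA^d\lr\mbA^n,\qquad(x,t)\longmapsto(x_1,\,x_2,\,x_3+t_1,\,t_2,\ldots,t_d).$$
It is \'etale because $(x_1,x_2)$ is \'etale on $S$. Its restriction to $S\times\{0\}$ is an immersion, so it induces an isomorphism of completed residue fields at $(\eta,0)$. By \cite[Thm. 3.4.1]{Ber}, $\Phi$ maps an open neighborhood $W$ of $(\eta,0)$ isomorphically onto an open subset of $\mbA^{n,\an}$. Shrinking $W$, we may assume that its image is bounded. By our assumption on $p$, there are arbitrarily large $c_1,\ldots,c_p$ as in \eqref{eq:point}. Hence $W$ contains a point $x_c$, at which the lemma fails in bidegree $(p,1)$.

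Every nonempty open subset of $Z$ contains a $K$-point and therefore an open polydisc of dimension $n$. After scaling, $W$ embeds into this polydisc as an open subset.
\end{proof}

\begin{thm}\label{thm:main}
Assume that $k$ is not algebraic over a finite field.
\begin{enumerate}
\item There is an abelian surface with good reduction over $K$ on which the Poincar\'e lemma for currents fails in bidegree $(0,1)$.
\item On every smooth $K$-analytic space of pure dimension $n\geq3$, it fails in bidegree $(0,1)$ at a dense set of points. If $\Gamma$ is countable, then this holds in all bidegrees $(p,1)$ with $0\leq p\leq n-2$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $Y$ be the Jacobian from Prop. \ref{prop:collino}. Lift the underlying curve to a smooth projective curve over $K^\circ$. Its Jacobian is an abelian scheme with special fiber $Y$. Let $S$ be the generic fiber, and let $\eta\in S^\an$ be the point that reduces to the generic point of $Y$. Then (1) is Prop. \ref{prop:product} with $d=0$. Statement (2) follows from Prop. \ref{prop:smooth}, because $\mbR/\Gamma$ is infinite-dimensional if $\Gamma$ is countable.
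\end{proof}

\begin{cor}\label{cor:parshin}
Assume that $k$ is algebraic over a finite field. If the Poincar\'e lemma for currents holds in bidegree $(0,1)$ at all points of some nonempty smooth $K$-analytic space of pure dimension $n\geq3$, then $\mathrm{CH}^2(Y,1)\otimes\mbQ=0$ for every smooth projective surface $Y/k$.
\end{cor}
\begin{proof}
The group $k^\times$ is torsion, so $\mathrm{CH}^2(Y,1)\otimes\mbQ=I(Y)\otimes\mbQ$. Apply Prop. \ref{prop:smooth} with $p=0$.
\end{proof}

\end{document}
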